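\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\eps}{\varepsilon}

\title{Absolute continuity of perpetuities depending on a parameter\\ and Sinai's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

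\begin{document}
\maketitle

\begin{abstract}
We determine when the law of a perpetuity is absolutely continuous, for typical values of a real parameter on which its coefficients depend analytically. The coefficients may have any law, subject to weak moment conditions, and need to contract only on average. No separation or transversality is assumed. Using the same noise for all parameters turns the perpetuity into a random analytic function, and the threshold is the mutual information $h$ between this function and the first coefficient pair. The law is singular where the mean contraction rate exceeds $h$. Where the rate is below $h$, the law is absolutely continuous outside a parameter set of Hausdorff dimension zero. This settles Sinai's problem in the form conjectured by Peres, Simon and Solomyak: if the $A_n$ are independent and equal to $1\pm a$ with equal probabilities, then $1+A_1+A_1A_2+\cdots$ has a density for almost every $a\in(0,\sqrt3/2)$. An example shows that exceptional values of $a$ exist.
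\end{abstract}

\section{Introduction}

A perpetuity is a random series
\begin{equation}\label{eq:perp}
X=\sum_{n\ge1}A_1\cdots A_{n-1}B_n
\end{equation}
with i.i.d.\ coefficients $(A_n,B_n)$. Its law is the stationary law of the random affine maps $x\mapsto A_nx+B_n$, which are said to contract on average if $\chi=-\E\log|A_1|>0$. If $A_1\neq0$ a.s., this law is either absolutely continuous or singular (see Alsmeyer, Iksanov and R\"osler \cite[Theorem~1.3]{AIR}). It is hard to decide which when the coefficients have no density.

Motivated by a statistical version of the $3n+1$ problem, Sinai asked for which $a\in(0,1)$ the law $\nu_a$ of
\begin{equation}\label{eq:sinai}
1+A_1+A_1A_2+\cdots,\qquad \P(A_n=1+a)=\P(A_n=1-a)=\tfrac12,
\end{equation}
is absolutely continuous. The question is recorded by Peres, Simon and Solomyak \cite{PSS}. The law is singular for $a\ge\sqrt3/2$, where $\chi$ is at least the entropy $\log2$, and these authors predicted absolute continuity for almost every $a<\sqrt3/2$. They proved a randomly perturbed version, in which every $A_n$ is multiplied by an independent error with a density.

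Much is known for finitely many maps which all contract. Solomyak \cite{Sol} treated almost every Bernoulli convolution. Hochman \cite{Ho} computed the dimension in non-degenerate analytic families. Building on this, Shmerkin \cite{Sh} and Shmerkin and Solomyak \cite{ShS} obtained absolute continuity outside a parameter set of dimension zero for maps with a common ratio. Unequal ratios were treated by Saglietti, Shmerkin and Solomyak \cite{SSS}, for almost every vector of ratios, and by K\"aenm\"aki and Orponen \cite{KO}, in certain analytic families. More recently, the dimension has been determined without separation assumptions \cite{KK3,OAI}, and there are sharp results for rational and algebraic Bernoulli convolutions \cite{Rat,Alg}. When some maps expand, Kittle and Kogler proved a dimension formula under a separation condition \cite{KK2}. They also proved absolute continuity when entropy divided by $\chi$ exceeds a large constant which depends on the separation rate \cite{KK1}, and this gives explicit algebraic examples. None of these results yields the prediction of \cite{PSS}.

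In this paper we prove the prediction, as a special case of a theorem on general analytic families $(A_n(\theta),B_n(\theta))$. We regard $\theta\mapsto X(\theta)$ as one random function and put
\[
h=I\big((A_1,B_1);X\big),
\]
the mutual information between the first pair of coefficient functions and the whole function $X$. Theorem~\ref{th:main} states that the law of $X(\theta)$ is singular if $\chi(\theta)>h$, and absolutely continuous if $\chi(\theta)<h$, outside a set of dimension zero. The theorem has no non-degeneracy hypothesis, since any degeneracy of the family is accounted for in $h$. Often one convenient parameter value reveals $h$. For \eqref{eq:sinai} this value is $a=1$, which lies outside the range of interest.

The overall plan is that of \cite{Sh,SSS}. We condition on the unordered contents of long blocks of coefficients, and write the conditional law as a convolution of a measure of dimension one and a measure with power Fourier decay. Three things have to be shown: (A) the partial sums of \eqref{eq:perp} at a single $\theta$, observed with exponential precision, carry information at a rate close to $h$; (B) a rate above $\chi(\theta)$ forces dimension one; and (C) swapping neighbouring coefficients produces Fourier decay.

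Part (A) takes the place of exponential separation. The compactness argument of \cite{Ho} is not available, because with expanding maps the partial sums are not uniformly bounded in the parameter. We decode only one coefficient at a time, on an event where the partial sum is bounded on a complex disc, and then apply the chain rule for information.

Part (B) follows the idea of collecting variance at one scale from many independent pieces of the sum, which goes back to Hochman \cite{Ho} and Varj\'u \cite{Va} and was developed by Kittle and Kogler \cite{KK1,KK2}. We give a direct proof for the conditional laws. Part (C) is a version of the Erd\H os--Kahane argument (see \cite{60} and, for random measures, \cite{SSS}) along a sequence of stopping times.

The remaining sections are arranged in this way. Section~2 contains the model, the main theorem and the entropy which we use. Parts (A) and (B) are carried out in Section~3. Section~4 treats part (C) and completes the proof. In Section~5 we apply the theorem to Sinai's problem, to exponential functionals of random walks and to GARCH and autoregressive processes. Three technical lemmas are proved in an Appendix.

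We write $\|F\|_D=\sup_D|F|$, and $U(x,\rho)=(x-\rho,x+\rho)$. The letter $Z$ denotes a standard normal variable independent of everything else. For a random variable $c$, $\Ent(c)$ is its Shannon entropy, which is $\infty$ if $c$ is not discrete. The dimension of a set is its Hausdorff dimension. Besides the chain rule and the data processing inequality, we use two facts on mutual information in Polish spaces \cite{Pi}: it is the supremum of its values over finite quantizations, and it is lower semicontinuous under weak convergence of the joint law.

\section{Analytic families of perpetuities and the information threshold}

\subsection{Definition of the model}

Let $\Theta\subset\R$ be an open interval. A \emph{letter} is a pair $u=(A_u,B_u)$ of real analytic functions on $\Theta$, viewed as an element of $C(\Theta)^2$. For a word $w=w_1\cdots w_n$ put
\[
A_w=A_{w_1}\cdots A_{w_n},\qquad B_w=\sum_{j=1}^nA_{w_1}\cdots A_{w_{j-1}}B_{w_j},
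\]
so that $x\mapsto A_wx+B_w$ is the composition of the corresponding affine maps. Let $\omega_n=(A_n,B_n)$, $n\in\N$, be i.i.d.\ letters, and write $\omega_i^n=\omega_i\cdots\omega_n$. Our standing assumption is the following.

\begin{itemize}
\item[(M)] Every $\theta_0\in\Theta$ is the centre of an open disc $D\subset\mathbb C$, with $D\cap\R\subset\Theta$, to which $A_1$ and $B_1$ a.s.\ extend holomorphically, and $\E\|A_1\|_D^\kappa<1$ and $\E\|B_1\|_D^\kappa<\infty$ for some $\kappa\in(0,1]$.
\end{itemize}

Put $\chi(\theta)=-\E\log|A_1(\theta)|\in(0,\infty]$. If the two moments in (M) are finite and $\chi(\theta_0)>0$, then the first becomes smaller than $1$ after shrinking $\kappa$ and $D$. For finitely many letters, (M) therefore says only that $\chi>0$ on $\Theta$. Under (M),
\begin{equation}\label{eq:Xstar}
X^*=\sum_{n\ge1}\|A_1\|_D\cdots\|A_{n-1}\|_D\|B_n\|_D\quad\text{satisfies}\quad \E (X^*)^\kappa<\infty .
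\end{equation}
Hence $B_{\omega_1^n}$ converges a.s., uniformly on $D$, and \eqref{eq:perp} defines a random analytic function $X$ on $\Theta$. Let $\nu_\theta$ be the law of $X(\theta)$.

\begin{definition}[Regular parameters and threshold]
A parameter $\theta_0$ is \emph{regular} if $\E\log^+\|1/A_1\|_J<\infty$ for some interval $J$ with $\theta_0$ in its interior. The open set of regular parameters is denoted by $\Theta_*$. The \emph{information threshold} is $h=I(\omega_1;X)\in[0,\infty]$.
\end{definition}

On $\Theta_*$ the function $\chi$ is finite and continuous. We call $(D,J)$ an \emph{admissible pair} if $D$ is as in (M), $J\subset\Theta_*$ is the closed interval with the same centre and a quarter of the radius, and $\E\log^+\|1/A_1\|_J<\infty$. Every regular parameter is the centre of arbitrarily small admissible pairs.

\subsection{Smoothed entropy}

Let $Y$ have law $\mu$ with $\E\log(1+|Y|)<\infty$, and let $\mathfrak h$ denote differential entropy. For $t\in\R$ define
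\[
\HH(\mu;t)=\HH(Y;t)=I(Y;Y+e^{-t}Z)=\mathfrak h(Y+e^{-t}Z)-\mathfrak h(e^{-t}Z).
\]
The \emph{information dimension} of $\mu$ is $\dim\mu=\lim_{t\to\infty}\HH(\mu;t)/t$, if the limit exists. For finitely supported $\mu$ we also put
\[
d(\mu;t)=d(Y;t)=e^{2t}\,\E\Var(Y\mid Y+e^{-t}Z)=\E\Var(Z\mid Y+e^{-t}Z)\in[0,1].
\]

\begin{lemma}\label{le:H}
\begin{itemize}
\item[(a)] The function $\HH(Y;\cdot)$ is non-negative, non-decreasing and $1$-Lipschitz. For $t\ge0$ it is at most $t+2\E\log(1+|Y|)+C$, with an absolute constant $C$.
\item[(b)] $\HH(\mu;t)$ is concave in $\mu$. If $\mu$ is absolutely continuous, then $\dim\mu=1$.
\item[(c)] $\HH(aY+b;t)=\HH(Y;t+\log|a|)$ for $a\ne0$, and $\HH(Y+Y';t)\ge\HH(Y;t)$ if $Y'$ is independent of $Y$. Both statements also hold for $d$.
\item[(d)] For finitely supported $\mu$ we have $\partial_t\HH(\mu;t)=d(\mu;t)$, and $d(\mu;t+v)\le e^{2v}d(\mu;t)$ for $v\ge0$.
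\end{itemize}
\end{lemma}

\begin{proof}
Adding independent noise increases differential entropy and mean square error, and decreases information. This gives the first sentence of (a) and the inequality in (d). The upper bound in (a) follows by comparing the density of $Y+e^{-t}Z$ with $\frac12(1+|x|)^{-2}$. Concavity in (b) is that of $\mathfrak h$. An absolutely continuous $\mu$ is a mixture in which a law $\mu_1$ with bounded density has weight arbitrarily close to $1$, and $\HH(\mu_1;t)\ge t-O(1)$. Part (c) follows by scaling and by conditioning on $Y'$. The identity in (d) is the I--MMSE formula of Guo, Shamai and Verd\'u \cite[Theorem~1]{GSV}.
\end{proof}

\subsection{The main result}

\begin{theorem}[Information threshold]\label{th:main}
Assume (M).
\begin{itemize}
\item[(a)] For every $\theta\in\Theta_*$ the dimension $\dim\nu_\theta$ exists and is at most $h/\chi(\theta)$. If $\chi(\theta)>h$, then $\nu_\theta$ is singular.
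\item[(b)] There is a set $\EE$ of Hausdorff dimension zero such that, for every $\theta\in\Theta_*\setminus\EE$,
\[
\dim\nu_\theta=\min\{1,h/\chi(\theta)\},
\]
and $\nu_\theta$ is absolutely continuous if $\chi(\theta)<h$.
\end{itemize}
\end{theorem}

\begin{remark}
The proof does not identify $\EE$, so it does not establish absolute continuity for any prescribed parameter. It gives no regularity of the density and does not address the critical case $\chi(\theta)=h$.
\end{remark}

\section{Conditional laws - entropy and dimension}

\subsection{Preliminary results}

Fix $r_0\in\N$, put $r=r_0+5$, and cut the sequence of letters into blocks $W_k=\omega_{(k-1)r+1}^{kr}$. The first $r_0$ letters of a block form its \emph{head} and the last five its \emph{tail}. The \emph{type} $T_k$ of $W_k$ consists of the head as an unordered multiset and the tail as an ordered word. Let $\G=\sigma(T_k:k\in\N)$. Given $\G$, the blocks are independent and each head is in uniformly random order.

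For a regular $\theta$ put
\[
s_k=-\log|A_{W_k}(\theta)|,\qquad S_n=s_1+\dots+s_n,\qquad \gamma=\E s_1=r\chi(\theta).
\]
The variable $s_k$ is an integrable function of $T_k$, and its negative part has an exponential moment. Let $\mu$ be the conditional law of $X(\theta)$ given $\G$, and let $F(t)=\E\HH(\mu;t)$.

The next proposition adapts an argument which is standard for self-similar measures; cf.\ Feng and Hu \cite{FH} and \cite[Section~3]{SSS}.

\begin{proposition}[Information and dimension]\label{pr:dim}
Let $\theta$ be regular.
\begin{itemize}
\item[(a)] The limits $\alpha=\lim_{t\to\infty}F(t)/t$ and $\dim\nu_\theta$ exist, $\alpha\le\dim\nu_\theta\le1$, and
\[
I(W_1;X(\theta)\mid\G)=\alpha\gamma,\qquad I(\omega_1;X(\theta))=\chi(\theta)\dim\nu_\theta .
\]
\item[(b)] Almost surely, $\liminf_{\rho\to0}\log\mu(U(x,\rho))/\log\rho\ge\alpha$ for $\mu$-almost every $x$.
\end{itemize}
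\end{proposition}

\begin{proof}
We omit $\theta$. Let $\mathsf S$ be the shift by one block, $X'=X\circ\mathsf S$ and $\mu'=\mu\circ\mathsf S$. Then $X=A_{W_1}X'+B_{W_1}$, and $X'$ has law $\mu'$ given $\G$ and $W_1$. Moreover $\mu'$ is independent of $W_1$.

(a) By Lemma~\ref{le:H}(c),
\[
I(W_1;X+e^{-t}Z\mid\G)=F(t)-\E F(t-s_1).
\]
By data processing and lower semicontinuity, the left-hand side increases to $\mathcal I=I(W_1;X\mid\G)$ as $t\to\infty$. The integral of the right-hand side over $[0,t]$ equals
\[
\E\int_{t-s_1}^tF-\E\int_{-s_1}^0F .
\]
We use Lemma~\ref{le:H}(a) and \eqref{eq:Xstar}. The second term is finite. The first differs from $\gamma F(t)$ by at most $\E(s_1^-)^2+\E[s_1^+\min\{s_1^+,F(t)\}]$, which is $o(t)$ by dominated convergence. Dividing by $t$ gives $\mathcal I=\gamma\lim F(t)/t$.

The same computation with single letters in place of blocks, and without conditioning, gives the formula for $\dim\nu_\theta$. The inequalities follow from Lemma~\ref{le:H}(a) and (b).

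(b) For each possible value $w$ of $W_1$ given $\G$, let $\mu_w$ be the image of $\mu'$ under $x\mapsto A_wx+B_w$. Define
\[
g_\rho=\log\frac{\mu_{W_1}(U(X,\rho))}{\mu(U(X,\rho))}\le\log r_0! .
\]
By the differentiation theorem for measures, $g_\rho$ converges a.s.\ as $\rho\to0$ to $\log(d\mu_{W_1}/d\mu)(X)$, whose mean is $\mathcal I$. A finite cover by intervals has a subcover of multiplicity at most two. Hence, for $y>0$,
\[
\mu_w\{x:\mu_w(U(x,\rho))<e^{-y}\mu(U(x,\rho))\text{ for some }\rho\}\le2e^{-y}.
\]
It follows that $\inf_\rho g_\rho$ is integrable and that $\E\inf_{\rho<\rho_0}g_\rho\to\mathcal I$ as $\rho_0\to0$.

Since $\mu_{W_1}(U(X,\rho))=\mu'(U(X',\rho e^{s_1}))$, iteration gives
\[
-\log\mu(U(X,\rho))\ge\sum_{k=0}^{n-1}g_{\rho\exp(S_k)}\circ\mathsf S^k .
\]
Take $\rho=\rho_n=e^{-(\gamma+\eps)n}$. Then $\max_{k<n}\rho_ne^{S_k}\to0$ a.s. Birkhoff's theorem, applied to $\inf_{\rho<\rho_0}g_\rho$ with $\rho_0$ small, yields $\liminf_n-n^{-1}\log\mu(U(X,\rho_n))\ge\mathcal I$. Now use monotonicity in $\rho$ and let $\eps\to0$.
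\end{proof}

\subsection{Information at exponential precision}

For $i\ge0$ and $\ell\ge1$ let $\mu_{i,\ell}$ be the conditional law of $B_{W_{i+1}\cdots W_{i+\ell}}(\theta)$ given $\G$. It is finitely supported and depends only on $T_{i+1},\dots,T_{i+\ell}$.

\begin{proposition}[Entropy of partial sums]\label{pr:sep}
Let $(D,J)$ be admissible and $0<h_0<h$. There are $r_0\in\N$ and a set $\EE_1$ of dimension zero with the following property. For every $\theta\in J\setminus\EE_1$ there is $C>0$ such that
\begin{equation}\label{eq:ent}
\E\HH(\mu_{0,\ell};C\ell)\ge h_0r\ell\qquad\text{for all large }\ell .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1. Choice of constants.} Fix $h_1\in(h_0,h)$. The analytic function $X$ is determined by its values at the rational points of $J$. So there are a finite set $Q\subset J$ and a finite-valued Borel map $q$ with $I(q(\omega_1);X|_Q)>h_1$. By lower semicontinuity there is $\delta>0$ such that, for every random vector $V\in\R^Q$,
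\begin{equation}\label{eq:lsc}
\P\big(\|V-X\|_Q>2\delta\big)\le3\delta\quad\Longrightarrow\quad I(q(\omega_1);V)>h_1 .
\end{equation}
Choose $M\ge\delta$ with $\P(X^*>M)\le\delta$.

Let $e_j$ be the mutual information between $q(\omega_1)$ and the multiset $\{\omega_1,\dots,\omega_j\}$. Given this multiset, the law of $q(\omega_1)$ is the empirical law of $q(\omega_1),\dots,q(\omega_j)$. The law of large numbers therefore gives $e_j\to0$, and we can choose $r_0$ such that
\begin{equation}\label{eq:r0}
\sum_{j=1}^{r_0}(h_1-e_j)^+>h_0r .
\end{equation}

\textbf{Step 2. The exceptional set.} For $0\le i<r_0$ let $\G_i$ be generated by the multiset $\{\omega_{i+1},\dots,\omega_{r_0}\}$, the tail of $W_1$, and $T_2,T_3,\dots$. Given $\G_i$, the word $\omega_{i+1}^{\ell r}$ ranges over a set $\mathcal W_{i,\ell}$ of at most $(r_0!)^\ell$ words. Call $\theta\in J$ \emph{$(i,\ell,C)$-separated} if $|B_w(\theta)-B_{w'}(\theta)|>e^{-C\ell}$ for all $w,w'\in\mathcal W_{i,\ell}$ which satisfy
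\[
\|B_w\|_D\le M,\qquad\|B_{w'}\|_D\le M,\qquad\|B_w-B_{w'}\|_J>\delta .
\]
By Lemma~\ref{le:jensen}, for large $\ell$ the parameters which are not $(i,\ell,C)$-separated are covered by $k(r_0!)^{2\ell}$ intervals of length $Ke^{-C\ell/k}$. Here $k$ and $K$ do not depend on $\ell$ or $C$. The parameters for which this happens for infinitely many $\ell$ thus form a set of dimension at most $2k\log(r_0!)/C$. Take the union over $i$ and then the intersection over $C\in\N$. The result is a random set of dimension zero, and we let $\EE_1$ be the deterministic set which Lemma~\ref{le:fubini} associates with it.

Fix $\theta\in J\setminus\EE_1$. Almost surely there is $C$ such that $\theta$ is $(i,\ell,C)$-separated for all $i$ and all large $\ell$. Hence there is a deterministic $C_1$ such that, for all $i$ and all large $\ell$, $\theta$ is $(i,\ell,C_1)$-separated with probability at least $1-\delta$.

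\textbf{Step 3. Decoding one letter.} Let $w=\omega_{i+1}^{\ell r}$ and $O=B_w(\theta)+\sigma Z$, and put
\[
\iota_{i,\ell}(\sigma)=I(\omega_{i+1};O\mid\G_i).
\]
Suppose that $\sigma\le e^{-(C_1+1)\ell}$. Among the words of $\mathcal W_{i,\ell}$ with $\|B_{\hat w}\|_D\le M$, let $\hat w$ minimize $|B_{\hat w}(\theta)-O|$. If there is no such word, choose $\hat w$ arbitrarily.

If $\|B_w\|_D\le M$, then $|B_{\hat w}(\theta)-B_w(\theta)|\le2\sigma|Z|$. If in addition $2|Z|\le e^\ell$ and $\theta$ is $(i,\ell,C_1)$-separated, it follows that $\|B_{\hat w}-B_w\|_J\le\delta$. Moreover, with probability tending to one as $\ell\to\infty$, $B_w$ is within $\delta$ on $J$ of the perpetuity built from $\omega_{i+1},\omega_{i+2},\dots$. So there is $\ell_0$ such that, for $\ell\ge\ell_0$, we can apply \eqref{eq:lsc} to this shifted sequence with $V=B_{\hat w}|_Q$.

As $V$ is determined by $O$ and $\G_i$, we obtain $I(q(\omega_{i+1});O,\G_i)>h_1$. Subtracting $I(q(\omega_{i+1});\G_i)=e_{r_0-i}$ gives
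\begin{equation}\label{eq:iota}
\iota_{i,\ell}(\sigma)\ge(h_1-e_{r_0-i})^+,\qquad\ell\ge\ell_0,\quad\sigma\le e^{-(C_1+1)\ell}.
\end{equation}

\textbf{Step 4. Chain rule.} Put $C=C_1+2+r\E|\log|A_1(\theta)||$, and let now $O=B_{\omega_1^{\ell r}}(\theta)+e^{-C\ell}Z$. Then
\[
\E\HH(\mu_{0,\ell};C\ell)=I(\omega_1^{\ell r};O\mid\G)=\sum_{n=0}^{\ell r-1}I(\omega_{n+1};O\mid\G,\omega_1^n).
\]
Let $n=br+i$ with $0\le i<r_0$. Conditioning on $\G$ and $\omega_1^n$ is the same as conditioning on $\omega_1^n$ and on the shift of $\G_i$ by $b$ blocks, and the latter involves only the letters after $\omega_n$. Since $O=B_{\omega_1^n}(\theta)+A_{\omega_1^n}(\theta)B_{\omega_{n+1}^{\ell r}}(\theta)+e^{-C\ell}Z$, the term with index $n$ equals
\[
\E\,\iota_{i,\ell-b}\big(e^{-C\ell}/|A_{\omega_1^n}(\theta)|\big).
\]
By the law of large numbers, with probability $1-o(1)$ the argument is at most $e^{-(C_1+1)\ell}$ for all $n\le\ell r$. Summing \eqref{eq:iota} over $i<r_0$ and $b\le\ell-\ell_0$, and using \eqref{eq:r0}, proves \eqref{eq:ent}.
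\end{proof}

\subsection{Dimension of the conditional laws}

\begin{proposition}[Excess entropy forces full dimension]\label{pr:full}
If $\theta$ is regular and \eqref{eq:ent} holds, then $\alpha\ge\min\{1,h_0/\chi(\theta)\}$.
\end{proposition}

\begin{proof}
We assume that $\alpha\gamma<h_0r$ and show that $\alpha=1$. Write $d_{i,\ell}(t)=d(\mu_{i,\ell};t)$. Given $\G$, the variable $X(\theta)$ is the sum of a variable with law $\mu_{0,\ell}$ and an independent one, so that
\begin{equation}\label{eq:dom}
\E\HH(\mu_{0,\ell};t)\le F(t).
\end{equation}
Choose $c>0$ with $\alpha(\gamma+c)+2c\le h_0r$, and enlarge $C$ so that $C>\gamma+c$. By \eqref{eq:ent}, \eqref{eq:dom} and Lemma~\ref{le:H}(d),
\begin{equation}\label{eq:excess}
\E\int_{(\gamma+c)\ell}^{C\ell}d_{0,\ell}(t)\,dt\ge c\ell\qquad\text{for all large }\ell .
\end{equation}
We shall twice use the following observation. For real numbers $t_0,\dots,t_G$ and $L>0$, the intervals $[t_g,t_g+L]$, $g<G$, cover $[t_0,t_G]$ up to a set of length at most $\sum_{g<G}(t_{g+1}-t_g-L)^+$.

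\textbf{Step 1. One piece of the sum.} We claim that there is $\delta>0$ such that for every $R>0$ there are $\ell,G\in\N$ with
\begin{equation}\label{eq:one}
\frac1G\sum_{g=0}^{G-1}\E\,d_{0,\ell}(x+S_{\ell+g})\ge2\delta,\qquad|x|\le R .
\end{equation}
Take $\ell$ large, $G=\lceil C\ell/\gamma\rceil\le2C\ell/\gamma$ and $t_g=x+S_{\ell+g}$. With probability $1-o(1)$ as $\ell\to\infty$, uniformly in $|x|\le R$, we have $t_0\le(\gamma+c)\ell$ and $t_G\ge C\ell$. Choose $L$ with $(2C/\gamma)\E(s_1-L)^+\le c/4$. On $[t_g,t_g+L]$ we have $d_{0,\ell}\le e^{2L}d_{0,\ell}(t_g)$. Thus \eqref{eq:excess} gives
\[
c\ell\le Le^{2L}\sum_{g<G}\E\,d_{0,\ell}(t_g)+\frac{c\ell}4+o(\ell),
\]
and \eqref{eq:one} holds with $\delta=c\gamma/(8CLe^{2L})$.

\textbf{Step 2. Many pieces at the same scale.} Fix $\eps\in(0,1)$, choose $L'\ge1$ with $\E(s_1-L')^+\le\eps$, and put $\eps'=\eps/L'$. Let $K$ and $v$ be given by Lemma~\ref{le:clt} for $\delta$ and $\eps'$. Choose $m$ such that a binomial variable with parameters $m$ and $\delta$ is at least $K$ with probability at least $1-\eps'$.

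Put $n_0=0$. For $j=1,\dots,m$ in turn, choose $R_j$ with $\P(|S_{n_{j-1}}|+L'>R_j)\le\eps'/m$, let $\ell_j,G_j$ be given by Step~1 for $R_j$, and put $n_j=n_{j-1}+\ell_j+G_j$. We claim that
\begin{equation}\label{eq:many}
\E\big[1-d_{0,N}(S_n+y-v)\big]\le3\eps',\qquad n_m\le n\le N,\quad 0\le y\le L'.
\end{equation}
To see this, put $i(j,g)=n-n_{j-1}-g-\ell_j$ and
\[
x_j=y+S_n-S_{n-n_{j-1}},\qquad\Gamma_j=\max_{0\le g<G_j}d_{i(j,g),\ell_j}\big(S_n+y-S_{i(j,g)}\big).
\]
Let $\mathcal F_j=\sigma(T_k:n-n_j<k\le n)$. Then $x_j$ is $\mathcal F_{j-1}$-measurable and $\Gamma_j$ is $\mathcal F_j$-measurable. With $i=i(j,g)$, the argument of $d_{i,\ell_j}$ above is $x_j+(S_{i+\ell_j+g}-S_i)$, and $T_{i+1},\dots,T_{i+\ell_j+g}$ are independent of $\mathcal F_{j-1}$. On $\{|x_j|\le R_j\}$, \eqref{eq:one} therefore gives $\E[\Gamma_j\mid\mathcal F_{j-1}]\ge2\delta$, and hence $\P(\Gamma_j\ge\delta\mid\mathcal F_{j-1})\ge\delta$.

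So the number of $j$ with $\Gamma_j\ge\delta$ or $|x_j|>R_j$ stochastically dominates the binomial variable. By the choice of the $R_j$, with probability at least $1-2\eps'$ at least $K$ of the $\Gamma_j$ are at least $\delta$.

Condition on $\G$ and pick a maximizing $g$ for each such $j$. The corresponding stretches of blocks $(i,i+\ell_j]$ are disjoint, because the $j$th lies in $(n-n_j,n-n_{j-1}]$. Their contributions to $B_{W_1\cdots W_N}(\theta)$ are independent of each other and of the remaining terms. Each has the law $\mu_{i,\ell_j}$ scaled by $\pm e^{-S_i}$, so its value of $d$ at $t=S_n+y$ is $\Gamma_j$. Lemmas~\ref{le:clt} and \ref{le:H}(c) give $d_{0,N}(S_n+y-v)\ge1-\eps'$, and \eqref{eq:many} follows.

\textbf{Step 3. Summation over scales.} For large $t$ put $N=\lceil2t/\gamma\rceil$. If $S_N\ge t+v$, then $[0,t]\subset[S_0-v,S_N-v]$. Covering with the intervals $[S_n-v,S_n-v+L']$, $n<N$, and using \eqref{eq:many}, we get
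\[
\E\int_0^t(1-d_{0,N})\le t\,\P(S_N<t+v)+N\eps+L'n_m+3N\eps=\frac{8\eps}\gamma t+o(t).
\]
By \eqref{eq:dom} and Lemma~\ref{le:H}(d), $F(t)\ge\E\int_0^td_{0,N}$. Hence $\alpha\ge1-8\eps/\gamma$, and $\eps$ was arbitrary.
\end{proof}

\section{Swapped letters - Fourier decay and absolute continuity}

\subsection{Preliminary results}

For letters $u,u'$ put
\[
\Delta(u,u')=B_{uu'}-B_{u'u}=(1-A_{u'})B_u-(1-A_u)B_{u'} .
\]
For a tail $u=u_1\cdots u_5$ define the meromorphic functions
\[
\varphi_u=\frac{\Delta(u_1,u_2)}{A_u},\qquad\psi_u=\frac{\Delta(u_4,u_5)}{A_{u_4u_5}},\qquad
\lambda_u=\frac{\psi_u}{\varphi_u}=\frac{A_{u_1u_2u_3}\Delta(u_4,u_5)}{\Delta(u_1,u_2)},
\]
the last one when $\Delta(u_1,u_2)\not\equiv0$. We write $\varphi_k,\psi_k,\lambda_k$ when $u$ is the tail of $W_k$, and $\Lambda_k=A_{W_1\cdots W_k}$. All these functions are $\G$-measurable.

Let $\eta_k,\eta_k'$ be independent fair $\{0,1\}$-valued variables, independent of the letters. In the tail of $W_k$, swap the first two letters if $\eta_k=1$ and the last two if $\eta'_k=1$. This does not change the law of the sequence of letters. At a regular $\theta$ it changes the perpetuity into
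\[
X(\theta)-\sum_{k\ge1}\Lambda_k(\theta)\big(\eta_k\varphi_k(\theta)+\eta'_k\psi_k(\theta)\big),
\]
where the series converges a.s.\ because both perpetuities do. Given $\G$, the two terms are independent. If $\varrho$ is the conditional law of minus the series, then
\begin{equation}\label{eq:conv}
\nu_\theta=\E[\mu*\varrho],\qquad|\hat\varrho(\xi)|=\prod_{k\ge1}\big|\cos(\pi\xi\Lambda_k\varphi_k)\cos(\pi\xi\Lambda_k\psi_k)\big|,
\end{equation}
where $\hat\varrho(\xi)=\int e^{2\pi i\xi x}\varrho(dx)$.

Put $\|f\|_{C^1}=\|f\|_J+\|f'\|_J$, a submultiplicative norm. We call a tail $u$ \emph{$(J,C_0)$-good}, where $C_0\ge1$, if $A_u$ has no zero on $J$, the functions $\varphi_u$, $1/\varphi_u$ and $\lambda_u$ have $C^1$-norm at most $C_0$, and $|\lambda_u'|\ge1/C_0$ on $J$.

\begin{lemma}\label{le:good}
Suppose that $\chi(\theta)<h$ for some regular $\theta$. Then every regular $\theta_0$ outside a countable set is the centre of an admissible pair $(D,J)$ such that, for some $C_0$, the tail of $W_1$ is $(J,C_0)$-good with positive probability.
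\end{lemma}

\begin{proof}
Since regular parameters exist, $A_1\not\equiv0$ a.s. Let $u$ be the tail of $W_1$. We first show that with positive probability $\lambda_u$ is defined and non-constant.

For a letter $o$ with $A_o\not\equiv1$ put $z=B_o/(1-A_o)$. Then $B_n=(1-A_n)z+\Delta(\omega_n,o)/(1-A_o)$, and telescoping gives, where $A_o\ne1$,
\begin{equation}\label{eq:tel}
X=z+\frac1{1-A_o}\sum_{n\ge1}A_1\cdots A_{n-1}\Delta(\omega_n,o).
\end{equation}
If $\Delta(\omega_1,\omega_2)\equiv0$ a.s., Fubini's theorem provides such an $o$ with $\Delta(\omega_1,o)\equiv0$ a.s. Then $X$ is deterministic and $h=0$, a contradiction.

So $\Delta(\omega_1,\omega_2)\not\equiv0$ with positive probability. Suppose that $\lambda_u$ is a.s.\ constant whenever it is defined. Fixing typical values of the other letters and varying $u_3$, we see that $A_1$ is a.s.\ a real multiple of one function $A_*$. Varying $(u_4,u_5)$, we see that $\Delta(\omega_1,\omega_2)$ is a.s.\ a real multiple of one function $\Delta_*\not\equiv0$. With positive probability $\lambda_u$ is then a non-zero multiple of $A_*^3$, so $A_*$ is constant. Thus $\chi$ is constant, all parameters are regular, and \eqref{eq:tel} with a typical $o$ gives $X=z+X_0\Delta_*$ for a real random variable $X_0$. If $\Delta_*(\theta)\ne0$, then $X(\theta)$ determines $X$, and Proposition~\ref{pr:dim}(a) gives $h=I(\omega_1;X(\theta))\le\chi$. This is again a contradiction.

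Consequently the random analytic function $\Xi=\lambda_u'\,\Delta(u_1,u_2)^3$, set to $0$ if $\lambda_u$ is undefined, is not identically zero with positive probability. The set of $\theta_0$ with $\Xi(\theta_0)=0$ a.s.\ therefore has no accumulation point in $\Theta$. For a regular $\theta_0$ outside this set, $A_u\varphi_u\lambda_u'$ is finite and non-zero at $\theta_0$ with positive probability. On this event $u$ is $(J,C_0)$-good for all small $J$ centred at $\theta_0$ and all large $C_0$, and the lemma follows.
\end{proof}

\subsection{Fourier decay}

\begin{proposition}[Power decay]\label{pr:four}
Let $(D,J)$ be admissible, and suppose that a tail is $(J,C_0)$-good with positive probability. For every $r_0$ there is a set $\EE_2$ of dimension zero such that for $\theta\in J\setminus\EE_2$ the following holds a.s.: there is $\beta>0$ with $|\hat\varrho(\xi)|\le|\xi|^{-\beta}$ for all large $|\xi|$.
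\end{proposition}

\begin{proof}
\textbf{Step 1. Stopping times.} Put $\tau_0=0$. Let $\tau_j$ be the first $k>\tau_{j-1}$ such that the tail of $W_k$ is good and $\prod_{n=r\tau_{j-1}+1}^{rk}\|A_n\|_D\le1/(2C_0^2)$. By (M) and Markov's inequality, the latter condition fails with a probability that is exponentially small in $k-\tau_{j-1}$. Hence $\E\tau_1<\infty$. By Wald's identity the i.i.d.\ variables
\[
\zeta_j=\sum_{n=r\tau_{j-1}+1}^{r\tau_j}\big(1+\log^+\|A_n\|_D+\log^+\|1/A_n\|_J\big)\ge1
\]
have finite mean. Below, $C$ is a deterministic constant which may be enlarged finitely many times.

For $j\ge1$ put $x_j=\xi\Lambda_{\tau_j}(\theta)\varphi_{\tau_j}(\theta)$ and $y_j=x_j\lambda_{\tau_j}(\theta)$. For $j\ge2$,
\begin{equation}\label{eq:rec}
x_{j-1}=x_jR_j(\theta),\quad y_{j-1}=x_j(R_j\lambda_{\tau_{j-1}})(\theta),\qquad R_j=\frac{\Lambda_{\tau_{j-1}}\varphi_{\tau_{j-1}}}{\Lambda_{\tau_j}\varphi_{\tau_j}} .
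\end{equation}
We have $|R_j|\ge2$ on $J$. Cauchy's estimate for $A_n'$ shows that $R_j$ and $R_j\lambda_{\tau_{j-1}}$ have $C^1$-norm at most $e^{C\zeta_j}$.

For large $|\xi|$ let $N=N(\xi,\theta)$ be the last index with $|x_N|\ge1$. It tends to infinity with $|\xi|$, and
\begin{equation}\label{eq:N}
|x_N|\le e^{C\zeta_{N+1}},\qquad|x_1|\ge2^{N-1},\qquad|\xi|\le C_0e^{\zeta_1+\dots+\zeta_{N+1}} .
\end{equation}
Let $\Phi(\xi,\theta)=\prod_j|\cos(\pi x_j)\cos(\pi y_j)|$. This function is continuous in $\xi$ and dominates $|\hat\varrho(\xi)|$.

Given $\rho,\eta\in(0,1/2)$, call $j\le N$ \emph{bad} if $x_j$ or $y_j$ is at distance more than $\rho$ from $\mathbb Z$. Let $\mathcal B_N$ be the set of $\theta\in J$ for which some $\xi$ with $N(\xi,\theta)=N$ has at most $\eta N$ bad indices. A bad index contributes a factor of at most $e^{-4\rho^2}$ to $\Phi$. If $\theta\notin\limsup_N\mathcal B_N$, then $\Phi(\xi,\theta)\le e^{-4\rho^2\eta N}$ for large $|\xi|$. By \eqref{eq:N} and the law of large numbers this is power decay.

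\textbf{Step 2. Covering $\mathcal B_N$.} Let $P_j\in\mathbb Z^2$ be a nearest lattice point to $(x_j,y_j)$. Consider two pairs $(\xi,\theta)$ and $(\tilde\xi,\tilde\theta)$ with the same $N$, and put $e_j=\max\{|x_j-\tilde x_j|,|y_j-\tilde y_j|\}$. From
\[
x_j\big(\lambda_{\tau_j}(\theta)-\lambda_{\tau_j}(\tilde\theta)\big)=(y_j-\tilde y_j)-(x_j-\tilde x_j)\lambda_{\tau_j}(\tilde\theta)
\]
and from \eqref{eq:rec} we obtain
\begin{equation}\label{eq:prop}
|x_j|\,|\theta-\tilde\theta|\le2C_0^2e_j,\qquad e_{j-1}\le e^{C\zeta_j}e_j .
\end{equation}
If $P_j=\tilde P_j$, then $e_j\le1$. So $P_j$ leaves at most $e^{C\zeta_j}$ possibilities for $P_{j-1}$. By \eqref{eq:N} there are at most $e^{C\zeta_{N+1}}$ possibilities for $P_N$. We now fix $C$.

Let $L\ge2$ be an integer, $\rho=e^{-CL}/5$ and $\eta=L^{-2}$. Suppose that $\zeta_j\le L$, that $P_j=\tilde P_j$, and that neither $j$ nor $j-1$ is bad for either pair. Then $e_j\le2\rho$, and the coordinates of $P_{j-1}$ and $\tilde P_{j-1}$ differ by at most $2\rho e^{CL}+2\rho<1$. Hence $P_{j-1}=\tilde P_{j-1}$.

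For a prescribed set of at most $\eta N$ bad indices, the number of sequences $(P_N,\dots,P_1)$ is therefore at most
\[
\exp\Big(C\zeta_{N+1}+C\sum_{j\le N}\zeta_j1_{\{\zeta_j>L\}}+2CL\eta N\Big).
\]
There are at most $e^{N\mathrm b(\eta)}$ such sets, where $\mathrm b$ is the binary entropy function. By \eqref{eq:N} and \eqref{eq:prop} with $j=1$, each sequence confines $\theta$ to a set of diameter at most $4C_0^22^{-N}$. The law of large numbers now shows that a.s.\ the dimension of $\limsup_N\mathcal B_N$ is at most
\[
\frac{\mathrm b(L^{-2})+C\,\E[\zeta_11_{\{\zeta_1>L\}}]+2C/L}{\log2}.
\]
This tends to $0$ as $L\to\infty$. Thus a.s.\ the set of $\theta$ for which $\Phi(\cdot,\theta)$ has no power decay has dimension zero, and Lemma~\ref{le:fubini} completes the proof.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{th:main}]
(a) By Proposition~\ref{pr:dim}(a) and data processing, $\chi(\theta)\dim\nu_\theta=I(\omega_1;X(\theta))\le h$. If $\chi(\theta)>h$, then $\nu_\theta$ is not absolutely continuous, by Lemma~\ref{le:H}(b). Since $A_1(\theta)\ne0$ a.s., it is singular by the law of pure types \cite[Theorem~1.3]{AIR}.

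(b) We may assume that $h>0$. Cover $\Theta_*$ by countably many intervals $J$ from admissible pairs. For each of them and each rational $h_0\in(0,h)$, Propositions~\ref{pr:dim}, \ref{pr:sep} and \ref{pr:full} give $\dim\nu_\theta\ge\min\{1,h_0/\chi(\theta)\}$ outside a set of dimension zero. A countable union of such sets has dimension zero, and the formula for $\dim\nu_\theta$ follows.

Now let $\theta_0$ be regular, with $\chi(\theta_0)<h$, and outside the countable set of Lemma~\ref{le:good}. Take $(D,J)$ from that lemma, and shrink it so that $\sup_J\chi<h_0<h$ for some $h_0$. The interiors of countably many such intervals cover all these $\theta_0$. Take $r_0$ and $\EE_1$ from Proposition~\ref{pr:sep}, and $\EE_2$ from Proposition~\ref{pr:four}. Let $\theta\in J\setminus(\EE_1\cup\EE_2)$. Then $\alpha=1$. Almost surely, $\mu$ has lower local dimension at least one $\mu$-a.e., and $|\hat\varrho(\xi)|\le|\xi|^{-\beta}$ for some $\beta\in(0,1)$ and all large $|\xi|$.

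We conclude as in Shmerkin \cite[Lemma~2.1]{Sh}. Let $\mu_n$ be the restriction of $\mu$ to
\[
\{x:|x|\le n,\ \mu(U(x,\rho))\le n\rho^{1-\beta/2}\text{ for all }\rho>0\}.
\]
Then $\mu_n$ increases to $\mu$ and has finite $(1-\beta)$-energy. Hence $\int|\hat\mu_n(\xi)|^2|\xi|^{-\beta}d\xi<\infty$, by \cite[Lemma~12.12]{Ma}, and $\mu_n*\varrho$ has a square integrable density. So $\mu*\varrho$ is a.s.\ absolutely continuous. By \eqref{eq:conv}, so is $\nu_\theta$.
\end{proof}

\section{Applications}

\subsection{Sinai's problem}

\begin{corollary}\label{co:sinai}
The law $\nu_a$ of \eqref{eq:sinai} is absolutely continuous for all $a\in(0,\sqrt3/2)$ outside a set of Hausdorff dimension zero.
\end{corollary}

\begin{proof}
Take $\Theta=(0,\sqrt2)$ and the two letters $(1\pm a,1)$. Then $\chi(a)=-\frac12\log|1-a^2|>0$ on $\Theta$, so (M) holds, and every $a\ne1$ is regular. At $a=1$ we have $X(1)=1$ if the first letter is $(1-a,1)$, and $X(1)\ge3$ otherwise. Thus $X$ determines $\omega_1$, and $h=\log2$. For $a\in(0,1)$, the inequality $\chi(a)<\log2$ is equivalent to $a<\sqrt3/2$.
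\end{proof}

The same proof applies to unequal probabilities $(p,1-p)$, with $h=\mathrm b(p)$. Indeed, $\chi$ is convex on $[0,1)$ and $\chi(0)=0$, so $\{a\in(0,1):\chi(a)>0\}$ is an interval ending at $1$.

The exceptional set in Corollary~\ref{co:sinai} is not empty. As in Neunh\"auserer \cite{Ne} for two contractions, a short exact overlap near the critical parameter causes singularity.

\begin{example}
Denote the two letters by $+$ and $-$, and consider the words $w={+}{-}{+}{+}{-}{-}{+}$ and $w'={-}{+}{+}{+}{+}{-}{-}$. They satisfy $A_w=A_{w'}$. Three swaps of neighbouring letters lead from $w'$ to $w$, and give
\[
B_w-B_{w'}=2a\big(1-(1-a)(2-a)(1+a)^3\big).
\]
The product $(1-a)(2-a)(1+a)^3$ exceeds $1.007$ at $a=0.863$ and is below $0.988$ at $a=0.866<\sqrt3/2$. So it equals $1$ at some $a_*$ in between. The value $X(a_*)$ does not change if an initial word $w$ is replaced by $w'$. These words start with different letters and have total probability $2^{-6}$. Therefore
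\[
I(\omega_1;X(a_*))\le\tfrac{63}{64}\log2<0.6824<\chi(0.863)<\chi(a_*).
\]
By Proposition~\ref{pr:dim}(a), $\dim\nu_{a_*}<1$, and $\nu_{a_*}$ is singular.
\end{example}

\subsection{Exponential functionals and time series}

\begin{corollary}\label{co:scale}
Let $c,c_1,c_2,\dots$ be i.i.d.\ real variables with $\E|\log|c||<\infty$ and $\E|c|^\kappa<\infty$ for some $\kappa>0$. Put $\theta_c=\exp(-\E\log|c|)$. The law of $\sum_{n\ge0}\theta^nc_1\cdots c_n$ is singular for $0<\theta<\theta_ce^{-\Ent(c)}$. It is absolutely continuous for all $\theta\in(\theta_ce^{-\Ent(c)},\theta_c)$ outside a set of Hausdorff dimension zero.
\end{corollary}

\begin{proof}
Take $\Theta=(-\theta_c,\theta_c)$, $A_n(\theta)=\theta c_n$ and $B_n=1$. Then (M) holds, every $\theta\ne0$ is regular, and $\chi(\theta)=\log(\theta_c/|\theta|)$. Since $X'(0)=c_1$, we have $h=I(c_1;c_1)=\Ent(c)$.
\end{proof}

\begin{example}
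(a) Let $(R_n)$ be a simple symmetric random walk. Szabados and Sz\'ekely \cite{SzS} showed that $\sum_{n\ge0}e^{R_n-mn}$ has a singular law for $m>1$, and left the range $0<m\le1$ open. Corollary~\ref{co:scale} with $c=e^{\pm1}$ gives singularity for all $m>\log2$, and absolute continuity for $m\in(0,\log2)$ outside a set of dimension zero.

(b) Consider the GARCH(1,1) recursion $\sigma_n^2=\alpha_0+(\beta_1+\alpha_1\epsilon_{n-1}^2)\sigma_{n-1}^2$ with positive parameters and i.i.d.\ noise $(\epsilon_n)$, which has a moment of some positive order. Let $\chi=-\E\log(\beta_1+\alpha_1\epsilon_1^2)$. Corollary~\ref{co:scale} applies on every ray $(\alpha_1,\beta_1)=\theta(\alpha_*,\beta_*)$. The stationary law of $\sigma_n^2$ is singular if $\chi>\Ent(\epsilon_1^2)$. It has a density if $0<\chi<\Ent(\epsilon_1^2)$, outside a set of dimension zero on the ray.

(c) For the AR(1) process, $A_n(\theta)=\theta\in(-1,1)$ and $B_n$ does not depend on $\theta$. Then $X(0)=B_1$ and $h=\Ent(B_1)$. If $B_1$ has a moment of some positive order, the stationary law has a density for $e^{-\Ent(B_1)}<|\theta|<1$ outside a set of dimension zero. For finitely supported noise this is the result of \cite{Sh}.
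\end{example}

\appendix
\section{Appendix to Sections 3 and 4}

The first lemma is a standard estimate for bounded analytic functions. The second turns random exceptional sets into deterministic ones, as in \cite{KO}. The third shows that many independent summands make a law nearly flat at one scale.

\begin{lemma}\label{le:jensen}
Let $D$ be an open disc with real centre, let $J$ be the closed interval with the same centre and a quarter of the radius, and let $M\ge\delta>0$. There are $k\in\N$ and $K,\eta_0>0$ with the following property. If $f$ is holomorphic on $D$, $\|f\|_D\le2M$, $\|f\|_J\ge\delta$ and $0<\eta<\eta_0$, then $\{\theta\in J:|f(\theta)|\le\eta\}$ is covered by $k$ intervals of length $K\eta^{1/k}$.
\end{lemma}

\begin{proof}
We may take $D$ to be the unit disc. Let $z_1,\dots,z_l$ be the zeros of $f$ in $|z|<1/2$, with multiplicities, and write $f(z)=g(z)\prod_i(z-z_i)/(1-\bar z_iz)$. Then $\|g\|_D\le2M$. On $J$ the $i$th factor has modulus between $|z-z_i|/2$ and $2/3$. Hence $\delta(3/2)^l\le\|g\|_J\le2M$, which bounds $l$ by some $k$.

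The function $\log(2M/|g|)$ is harmonic and non-negative in $|z|<1/2$, and at most $\log(2M/\delta)$ at some point of $J$. Harnack's inequality gives $|g|\ge\eta_0:=2M(\delta/2M)^9$ on $J$. If $|f(\theta)|\le\eta<\eta_0$, then $l\ge1$ and $\min_i|\theta-z_i|\le2(\eta/\eta_0)^{1/k}$.
\end{proof}

\begin{lemma}\label{le:fubini}
Let $\mathcal N\subset J$ be a random set such that $\{(\omega,\theta):\theta\in\mathcal N(\omega)\}$ is jointly measurable. If $\mathcal N$ has dimension zero a.s., then $\EE=\{\theta:\P(\theta\in\mathcal N)>0\}$ has dimension zero.
\end{lemma}

\begin{proof}
The set $\EE$ is Borel. If it had positive dimension, Frostman's lemma \cite[Theorem~8.8]{Ma} would give a probability measure $\mathfrak m$ on $\EE$ which vanishes on sets of dimension zero. Then $0=\E\,\mathfrak m(\mathcal N)=\int\P(\theta\in\mathcal N)\,\mathfrak m(d\theta)>0$.
\end{proof}

\begin{lemma}\label{le:clt}
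For all $\delta,\eps>0$ there are $K\in\N$ and $v\ge0$ with the following property. If $Y_1,\dots,Y_K$ are independent and finitely valued, and $d(Y_j;t)\ge\delta$ for all $j$, then $d(Y_1+\dots+Y_K;t-v)\ge1-\eps$.
\end{lemma}

\begin{proof}
By scaling we may assume that $t=0$. Put $\sigma=e^v$, let $\phi_\sigma$ be the density of $\sigma Z$, and for a law $\pi$ let $N(\pi)=\sigma\|\pi*\phi_\sigma'\|_1\le1$. This functional is convex and translation invariant.

Let $Y=\sum_jY_j$ have law $\pi$, and put $m=\E[Z\mid Y+\sigma Z]$. Then $\E|m|=N(\pi)$ and $\E m^4\le3$. H\"older's inequality gives
\begin{equation}\label{eq:hold}
1-d(Y;-v)=\E m^2\le3^{1/3}N(\pi)^{2/3}.
\end{equation}

Let $Z_1,\dots,Z_K$ be independent standard normal variables, independent of the $Y_j$, and condition on all $O_j=Y_j+Z_j$. The variables $U_j=Y_j-\E[Y_j\mid O_j]=\E[Z_j\mid O_j]-Z_j$ are conditionally independent and centred, and $\E|U_j|^3\le8\E|Z|^3\le13$. Their conditional variances $v_j$ are independent, with $\E v_j\ge\delta$ and $\E v_j^2\le3$. By Chebyshev's inequality, $V=\sum_jv_j$ satisfies $\P(V<K\delta/2)\le12/(K\delta^2)$.

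We use the central limit theorem in the Wasserstein distance $\mathsf W_1$ (see \cite[Corollary~4.2]{CGS}). It says that the conditional law $\pi_O$ of $\sum_jU_j$ satisfies
\[
\mathsf W_1\big(\pi_O,\mathcal N(0,V)\big)\le\frac{c_0}V\sum_j\E\big[|U_j|^3\mid O_j\big]
\]
with an absolute constant $c_0$. Since $\|\phi_\sigma''\|_1\le\sigma^{-2}$, we have $|N(\pi_1)-N(\pi_2)|\le\mathsf W_1(\pi_1,\pi_2)/\sigma$. Also $N(\mathcal N(0,V))\le\sigma/\sqrt V$. Therefore
\[
N(\pi)\le\E N(\pi_O)\le\frac{12}{K\delta^2}+\frac{26c_0}{\delta\sigma}+\sigma\sqrt{\frac2{K\delta}} .
\]
Choose first $\sigma$ and then $K$ large, and use \eqref{eq:hold}.
\end{proof}

\end{document}
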